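\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{claim}[lem]{Claim}
\newtheorem{Conj}{Conjecture}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}

\title{Profinite detection of Poincar\'e duality and fibring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Let \(G\) be a finitely generated virtually RFRS group, for instance a virtually compact special group. We prove that a bounded complex of finitely generated projective \(\bbz[G]\)-modules is acyclic as soon as it is acyclic with coefficients in every finite \(G\)-module. For cohomologically good virtually RFRS groups of type \(\FP\), we show that the profinite completion detects Poincar\'e duality in every dimension, that it determines the classes which fibre over \(\bbf_p\), and that Grothendieck's problem has a positive answer. In contrast, we construct a virtually special hyperbolic group of cohomological dimension \(3\) whose profinite completion has cohomological dimension at most \(2\).
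\end{abstract}

\maketitle

\section{Introduction}

Many geometric properties of a group \(G\) are statements about (co)homology with infinite coefficients. Splittings over finite subgroups are governed by \(\HH^1(G,\bbz[G])\), Poincar\'e duality by \(\HH^*(G,\bbz[G])\), and fibring by Novikov homology. The profinite completion \(\widehat G\) has direct access only to finite coefficients. To detect one of these properties in \(\widehat G\), one needs a way to pass from finite modules to infinite ones.

Jaikin-Zapirain, Souza and Zalesski \cite{JSZ26} recently did this for free splittings of LERF graphs of virtually free groups with virtually cyclic edge groups. They rely on the flatness of \(\bbf_p[\![\widehat G]\!]\) over \(\bbf_p[G]\) for virtually free \(G\). For larger groups, individual modules behave badly under completion: already a direct product of two free groups has non-zero finitely presented modules with no non-zero finite quotient. Our main result says that a \emph{complex} cannot disappear in this way. It holds for all virtually RFRS groups in the sense of Agol \cite{Ag08}, and so for all virtually special groups. A complex is called \emph{perfect} if it is bounded and its terms are finitely generated and projective.

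\begin{teo}\label{acyclic} Let \(G\) be a finitely generated virtually RFRS group and let \(C\) be a perfect complex of \(\bbz[G]\)-modules. If \(V\otimes_{\bbz[G]}C\) is acyclic for every finite \(G\)-module \(V\), then \(C\) is acyclic.
\end{teo}

In topological terms, let \(f\colon X\to Y\) be a map of finite connected complexes with \(\pi_1(Y)\) virtually RFRS. If \(f\) is a homology equivalence over every finite cover of \(Y\), then it is a homology equivalence over the universal cover. If \(f\) is also injective on fundamental groups, then it is a homotopy equivalence.

Recall that \(G\) is \emph{cohomologically good} if \(G\) and \(\widehat G\) have the same cohomology with finite coefficients. We denote by \(\cS\) the class of cohomologically good groups which have a finite index subgroup that is RFRS and of type \(\FP\). It contains every virtually compact special group, and hence all cubulated hyperbolic groups, right-angled Artin groups and limit groups.

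Goodness carries Poincar\'e duality from \(G\) to \(\widehat G\). The opposite direction is the difficult one; for limit groups in dimension two, see Wilton \cite{Wi21}. We obtain it in all dimensions.

\begin{teo}\label{duality} Let \(G\in\cS\) be of type \(\FP\). Then \(G\) is an orientable Poincar\'e duality group of dimension \(n\) if and only if \(\widehat G\) is. In particular, being a Poincar\'e duality group of dimension \(n\) is a profinite invariant of the groups of type \(\FP\) in \(\cS\).
\end{teo}

Grothendieck \cite{Gro70} asked whether a homomorphism between finitely presented residually finite groups is an isomorphism whenever its completion is. Platonov and Tavgen' \cite{PT86} found finitely generated counterexamples, and Bridson and Grunewald \cite{BG04} finitely presented ones. In both cases the target is virtually compact special. It turns out that the source can never be.

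\begin{cor}\label{grothendieck} Let \(u\colon H\to G\) be a homomorphism between groups in \(\cS\). If \(\widehat u\colon \widehat H\to\widehat G\) is an isomorphism, then so is \(u\).
\end{cor}

We say that a non-zero class \(\phi\in\HH^1(G,\bbq)\) \emph{fibres over} a field \(k\) if \(\ker\phi\) is of type \(\FP_\infty\) over \(k\). Friedl and Vidussi \cite{FV11} showed that finite covers detect the fibred classes of a \(3\)-manifold. Jaikin-Zapirain \cite{Ja20} proved that being fibred is a profinite invariant of \(3\)-manifolds, and Liu \cite{Li23} matched the fibred cones of hyperbolic ones; see also Xu's recent rigidity theorem \cite{Xu26}. Hughes and Kielak \cite{HK25} treated finite generation of kernels in LERF groups, as well as products of limit groups. For RFRS groups, the theorems of Kielak \cite{Ki20} and Fisher \cite{Fi24} decide whether \emph{some} finite index subgroup fibres, but not whether a given class does.

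\begin{teo}\label{fibring} Let \(G_1,G_2\in\cS\) have isomorphic profinite completions and let \(p\) be a prime. There is a linear isomorphism \(B\colon \HH^1(G_1,\bbq)\to\HH^1(G_2,\bbq)\) such that \(\phi\) fibres over \(\bbf_p\) if and only if \(B\phi\) does.
\end{teo}

Behind this lies an exact description of the fibred classes. For a group \(N\) of type \(\FP\) and an algebraically closed field \(k\), let \(Z(N)\) be its \emph{characteristic variety}: the set of characters \(\chi\colon \HH_1(N,\bbz)/\mathrm{torsion}\to k^\times\) with \(\HH_*(N,k_\chi)\neq0\). Suciu \cite{Su21} showed that tropicalized characteristic varieties obstruct fibring. We prove that, once all finite covers are taken into account, there is no other obstruction.

\begin{teo}\label{tropical} Let \(G\) be a virtually RFRS group of type \(\FP\) and let \(k\) be an algebraically closed field. A non-zero class \(\phi\in\HH^1(G,\bbq)\) fibres over \(k\) if and only if, for every subgroup \(N\) of finite index, neither \(\phi|_N\) nor \(-\phi|_N\) lies in \(\Trop Z(N)\).
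\end{teo}

The proofs treat \(\phi\) and \(-\phi\) separately. Thus they compute the rational points of the Bieri--Neumann--Strebel--Renz invariant \(\Sigma^\infty(G;k)\), and show that \(B\) preserves these points when \(k=\bbf_p\).

Theorem~\ref{acyclic} has no degree-by-degree version, and this failure can be seen in the groups themselves.

\begin{teo}\label{dimension} There is a torsion-free hyperbolic virtually compact special group \(G\) with \(\cd(G)=3\) and \(\cd(\widehat G)\leq2\). Moreover, no algorithm computes the cohomological dimension of a torsion-free hyperbolic virtually compact special group from a finite presentation.
\end{teo}

The proof shows that one cannot decide whether the second \v Cech cohomology of the boundary vanishes. This gives a negative answer to Epstein's question, recorded in \cite{Be04}, on computing the cohomology of the boundary of a hyperbolic group. Poincar\'e duality, on the other hand, is decidable for these groups (Corollary~\ref{algorithm}).

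\medskip

The paper is organized as follows. Section~\ref{sect:prelim} contains the background and the results that we quote. Section~\ref{sect:novikov} is the heart of the paper: it proves a version of Theorem~\ref{acyclic} over Novikov rings. There we combine Kielak's theorem with finite domination, in the spirit of Ranicki \cite{Ra95}, to replace a complex by a shorter one satisfying the same hypothesis. Theorems~\ref{acyclic} and~\ref{duality} and Corollary~\ref{grothendieck} are deduced in Section~\ref{sect:duality}, and Theorems~\ref{fibring} and~\ref{tropical} in Section~\ref{sect:fibring}. Theorem~\ref{dimension} is proved in Section~\ref{sect:dimension}, and Section~\ref{sect:further} lists what remains open.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}

Throughout, \(k\) is a field. Complexes consist of left modules, and matrices act on row vectors from the right. An acyclic perfect complex is contractible, so it stays acyclic after tensoring with any module. For a group \(N\) we put
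\[N'=\ker\big(N\to\HH_1(N,\bbq)\big)\,,\qquad A_N=N/N'\,,\]
and we write \(I_N\) for the augmentation ideal of its group ring.

We call a profinite group \(P\) an \emph{orientable Poincar\'e duality group of dimension \(n\)} if, for every prime \(p\), we have \(\HH^n_{\mathrm{ct}}(P,\bbf_p)\simeq\bbf_p\) and the cup product
\[\HH^i_{\mathrm{ct}}(P,V)\times\HH^{n-i}_{\mathrm{ct}}(P,V^*)\to\HH^n_{\mathrm{ct}}(P,\bbf_p)\]
is a perfect pairing for all \(i\in\bbz\) and all finite \(\bbf_p[\![P]\!]\)-modules \(V\).

\subsection{The class \texorpdfstring{\(\cS\)}{S}}

A group \(G\) is \emph{RFRS} if it has a chain \(G=G_0\geq G_1\geq\cdots\) of normal subgroups of finite index with trivial intersection and with \(G_i'\leq G_{i+1}\) for all \(i\). This property passes to subgroups and to \(G\times\bbz\). A virtually compact special group is virtually of type \(\mathrm F\), virtually RFRS (\cite{Ag08,HW08}) and cohomologically good (\cite[Prop. 3.8]{MZ16}), so it belongs to \(\cS\). Cubulated hyperbolic groups and limit groups are virtually compact special by \cite{Ag13} and \cite{Wis21}. The class \(\cS\) is closed under taking subgroups of finite index. By duality, a good group and its completion also have the same homology with finite coefficients.

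\subsection{Novikov rings}

Let \(\phi\colon G\to\bbz\) be a homomorphism. The \emph{Novikov ring} \(\Lambda_\phi(G)\) consists of the formal \(k\)-linear combinations of elements of \(G\) whose support meets each set \(\{\phi\leq c\}\) in a finite set. We use the same notation for subgroups of \(G\) and for quotients through which \(\phi\) factors. For a vector or matrix \(x\) of formal sums, \(v(x)\) is the minimum of \(\phi\) on the supports of its entries. The ring \(\Lambda_\phi(G)\) is complete with respect to \(v\).

If \(N\) has finite index in \(G\), then \(\Lambda_\phi(G)=\Lambda_\phi(N)\otimes_{k[N]}k[G]\) is free of rank \([G\colon N]\) over \(\Lambda_\phi(N)\). Thus a matrix \(T\) over \(k[G]\) or \(\Lambda_\phi(G)\) restricts to a larger matrix \(T|_N\) over the corresponding ring of \(N\). If \(L\unlhd G\) is contained in \(\ker\phi\), then \(\Lambda_\phi(G/L)\) is the quotient of \(\Lambda_\phi(G)\) by the closure of \(I_L\Lambda_\phi(G)\).

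We will use the following criterion of Bieri--Renz and Sikorav.

\begin{teo}[{\cite{BR88}, \cite[Sec. 5]{Fi24}}]\label{sikorav} Let \(G\) be of type \(\FP_\infty\). A non-zero \(\phi\colon G\to\bbz\) fibres over \(k\) if and only if \(\HH_*(G,\Lambda_\phi(G))=\HH_*(G,\Lambda_{-\phi}(G))=0\).
\end{teo}

Fibring over \(k\) depends only on the characteristic of \(k\), and is unaffected by passing to a subgroup of finite index.

\subsection{On results of Kielak and Jaikin-Zapirain}

\begin{teo}\label{kielak} Let \(G\) be a non-trivial finitely generated RFRS group. There is a division ring \(\D\supseteq k[G]\) with the following properties.
\begin{enumerate}[(i)]
\item Let \(N\unlhd G\) have finite index and let \(k[N]\to\mathbb L\) be a homomorphism to a field. Then \(\rk_{\mathbb L}(T|_N)\leq[G\colon N]\rk_\D(T)\) for every matrix \(T\) over \(k[G]\).
\item If a square matrix \(T\) over \(k[G]\) is invertible over \(\D\), then there are \(N\unlhd G\) of finite index and a non-zero \(\psi\colon N\to\bbz\) such that \(T|_N\) is invertible over both \(\Lambda_\psi(N)\) and \(\Lambda_{-\psi}(N)\).
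\end{enumerate}
\end{teo}

Here \(\D=\D_G\) is the Hughes-free division ring of fractions. Part (i) is the universality of \(\D_N\) (\cite[Cor. 1.3]{Ja21}), together with the isomorphism \(\D_G\simeq\D_N\otimes_{k[N]}k[G]\) (\cite{Gr20}). Part (ii) is \cite[Thm. 5.2]{Ki20} applied to the two-term complex defined by \(T\). Kielak works over \(\bbq\); for arbitrary fields see \cite[Appendix]{Ja21} and \cite[Sec. 6]{Fi24}.

\subsection{Tropicalization}

Let \(k\) be algebraically closed, let \(A\) be a free abelian group of finite rank, and let \(Z\subseteq\Hom(A,k^\times)\) be Zariski closed. We define \(\Trop Z\) as the set of \(\phi\in\Hom(A,\bbq)\) which are induced by a real valuation, trivial on \(k\), of the function field of an irreducible component of \(Z\). The next lemma goes back to Bieri and Groves \cite{BGr84}.

\begin{lem}\label{abelian} Let \(C\) be a perfect complex over \(k[A]\) whose homology has support \(Z\), and let \(\phi\colon A\to\bbz\) be non-zero. Then \(\Lambda_\phi(A)\otimes C\) is acyclic if and only if \(\phi\notin\Trop Z\).
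\end{lem}
\begin{proof} Let \(Y\) be a component of \(Z\). Then \(k(Y)\otimes C\) is not acyclic. If \(\phi\) is induced by a valuation of \(k(Y)\), the completion of \(k(Y)\) is a \(\Lambda_\phi(A)\)-algebra, so \(\Lambda_\phi(A)\otimes C\) is not acyclic either.

Suppose that \(\phi\notin\Trop Z\). We may assume that \(\phi(t)=1\) for some \(t\in A\). Let \(S\) be the image of \(k[\phi\geq0]\) in \(k(Y)\). If \(t\) were not a unit of \(S\), some discrete valuation of \(k(Y)\) would be non-negative on \(S\) and positive on \(t\), and it would induce a positive multiple of \(\phi\). Hence some element \(1-tf\) with \(f\in k[\phi\geq0]\) vanishes on \(Y\). A product of such elements annihilates \(\HH_*(C)\) and is a unit of \(\Lambda_\phi(A)\).
\end{proof}

\section{Acyclicity over Novikov rings}\label{sect:novikov}

In this section \(G\) is a finitely generated RFRS group and \(\phi\colon G\to\bbz\) is non-zero. We abbreviate \(\Lambda_\phi\) to \(\Lambda\). Our aim is the following theorem.

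\begin{teo}\label{main} Let \(C\) be a perfect complex over \(\Lambda(G)\). Suppose that
\begin{equation}\label{hyp}
\Lambda(G/N')\otimes_{\Lambda(G)}C\ \text{ is acyclic for every }N\unlhd G\text{ of finite index.}
\end{equation}
Then \(C\) is acyclic.
\end{teo}

We need completions in a second direction. Let \(N\leq G\) have finite index and let \(\psi\colon N\to\bbz\) be a homomorphism. Define \(\Lambda^\pm\) as the ring of formal sums \(\sum_{j\geq j_0}x_j\), where \(x_j\in\Lambda_{\pm\psi}(N)\) is supported on \(\phi^{-1}(j)\). Both rings contain \(\Lambda(N)\). For a formal sum \(x\), let \(x_{<0}\) and \(x_{\geq0}\) be its parts supported on \(\{\psi<0\}\) and \(\{\psi\geq0\}\). Observe that \(x_{<0}\in\Lambda(N)\) if \(x\in\Lambda^+\), and \(x_{\geq0}\in\Lambda(N)\) if \(x\in\Lambda^-\).

We regard the field \(\mathbb K=\Lambda(G/\ker\phi)\) as a quotient of \(\Lambda(G)\).

\begin{pro}\label{twosided} Let \(\Phi\) be an \(a\times a\) matrix over \(\Lambda(G)\) that is invertible over \(\mathbb K\). Then there are \(N\unlhd G\) of finite index and \(\psi\colon N\to\bbz\) such that \(\Phi|_N\) is invertible over both \(\Lambda^+\) and \(\Lambda^-\).
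\end{pro}
\begin{proof} We may assume that \(\phi(t)=1\) for some \(t\in G\) and, multiplying by a power of \(t\), that \(v(\Phi)\geq0\). Put \(K=\ker\phi\) and write
\[t^l\Phi=\sum_{i\geq l}T_{l,i}\,t^i\,,\]
where the \(T_{l,i}\) are \(a\times a\) matrices over \(k[K]\). Consider the block triangular matrices \(T_m=(T_{l,i})_{0\leq l,i\leq m}\).

The augmentation of \(T_m\) represents the action of \(\Phi\) on \((k[\![t]\!]/t^{m+1})^a\). Since \(\Phi\) is invertible over \(\mathbb K=k(\!(t)\!)\), its corank is bounded independently of \(m\). By Theorem~\ref{kielak}(i), so is the corank of \(T_m\) over \(\D\). The cokernel of \(T_{m-1}\) is the quotient of the cokernel of \(T_m\) by the last \(a\) basis vectors. Hence, for some \(m\), these vectors vanish in the cokernel of \(T=T_m\) over \(\D\). In other words, if \(Y=(0\ \cdots\ 0\ \mathrm{Id}_a)\), then \(T\) and \(\binom TY\) have the same rank \(\rho\) over \(\D\).

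Choose a \(\rho\times\rho\) submatrix \(S\) of \(T\) that is invertible over \(\D\), and let \(N\) and \(\psi\) be given by Theorem~\ref{kielak}(ii) for \(S\). We treat \(\Lambda^+\); the argument for \(\Lambda^-\) is identical. Put \(\mathcal N=\Lambda_\psi(N)\otimes_{k[N]}k[G]\), which we view as a right \(k[G]\)-module of formal sums on \(G\).

\begin{claim} \(\mathcal N^aY\subseteq\mathcal N^{a(m+1)}T\).
\end{claim}
\begin{proof} It suffices to show that the Schur complement of \(S|_N\) in \(\binom TY|_N\), a matrix over \(\Lambda_\psi(N)\), is zero. Let \(N_1\leq N\) be normal of finite index in \(G\) and put \(L=N_1\cap\ker\psi\). Over the field \(\Lambda_\psi(N_1/L)\), the matrix \(S|_{N_1}\) is invertible of size \([G\colon N_1]\rho\). By Theorem~\ref{kielak}(i), the rank of \(\binom TY|_{N_1}\) over this field is no larger. So the Schur complement maps to zero over \(\Lambda_\psi(N/L)\). As \(G\) is residually finite, these quotients separate the elements of \(\Lambda_\psi(N)\).
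\end{proof}

Let \(\mathcal N_j\) be the part of \(\mathcal N\) supported on \(\phi^{-1}(j)\). The entries of \(T\) and \(Y\) lie in \(k[K]\), so the claim also holds with \(\mathcal N_j\) in place of \(\mathcal N\). Thus for each \(u\in\mathcal N_j^a\) there are \(w_0,\ldots,w_m\in\mathcal N_j^a\) with
\[v\Big(\Big(\sum_{l}w_lt^l\Big)\Phi-ut^m\Big)>j+m\,.\]
Since \(\mathcal N_jt^m=\mathcal N_{j+m}\), successive approximation shows that \(\Phi\) acts surjectively on \((\Lambda^+\otimes_{k[N]}k[G])^a\). Therefore \(\Phi|_N\) has a left inverse over \(\Lambda^+\).

Finally, \(\Lambda^+\) embeds in the product of the analogous rings of the groups \(N/(N_1\cap\ker\phi\cap\ker\psi)\), with \(N_1\) as above. Each of these rings is a finite-dimensional algebra over a field of iterated Laurent series. Hence a left inverse of a square matrix over \(\Lambda^+\) is a two-sided inverse.
\end{proof}

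The next lemma is an analogue for Novikov rings of the square case of Ranicki's finite domination theorem \cite{Ra95}.

\begin{lem}\label{fredholm} Let \(\Phi\) be an \(a\times a\) matrix over \(\Lambda(N)\) that is invertible over \(\Lambda^+\) and \(\Lambda^-\), and put \(M=\ker\psi\). Then \(\Phi\colon\Lambda(N)^a\to\Lambda(N)^a\) has a continuous \(\Lambda(M)\)-linear retraction, and its cokernel is a topological direct summand of a finitely generated free \(\Lambda(M)\)-module.
\end{lem}
\begin{proof} Let \(\Phi_\pm^{-1}\) be the two inverses. For \(x\in\Lambda(N)^a\) define
\[r(x)=(x\Phi_+^{-1})_{<0}+(x\Phi_-^{-1})_{\geq0}\in\Lambda(N)^a\,.\]
This map is continuous and \(\Lambda(M)\)-linear, and \(r(x\Phi)=x\). So \(e(x)=x-r(x)\Phi\) is a continuous idempotent, whose image is isomorphic to the cokernel of \(\Phi\). Put \(y=x\Phi_+^{-1}-x\Phi_-^{-1}\). Then \(y\Phi=0\), and
\begin{equation}\label{twoways} e(x)=y_{\geq0}\Phi=-y_{<0}\Phi\,.\end{equation}
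Choose \(c\geq0\), independent of \(x\), such that \(v(y)\) and \(v(e(x))\) are at least \(v(x)-c\). Write \(\Phi=\Phi_0+\Phi_1\), where \(v(\Phi_1)>2c\) and \(\Phi_0\) has finite support, say in \(\{|\psi|\leq J\}\). Let \(\pi\) be the projection of \(\Lambda(N)^a\) onto the submodule \(F\) of vectors supported on \(\{|\psi|\leq J\}\). This is a finitely generated free \(\Lambda(M)\)-module.

By \eqref{twoways}, the part of \(e(x)\) with \(\psi<-J\) comes from \(y_{\geq0}\Phi_1\), and the part with \(\psi>J\) comes from \(y_{<0}\Phi_1\). For non-zero \(x\in\im e\) we get \(v(x-\pi x)>v(x)+c\), and so \(v(x-e\pi x)>v(x)\). Since \(\im e\) is complete, \(e\pi\) is an isometric automorphism of \(\im e\). It factors through \(F\), which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}] Observe first that \eqref{hyp} is preserved when we restrict \(C\) to a subgroup \(N\) of finite index. Indeed, if \(N_1\unlhd N\) has finite index, choose \(N_2\leq N_1\) normal of finite index in \(G\). Then \(\Lambda(N/N_2')\otimes_{\Lambda(N)}C=\Lambda(G/N_2')\otimes_{\Lambda(G)}C\) is acyclic, and \(N_2'\leq N_1'\).

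Suppose that \(C\) is concentrated in degrees \(0,\ldots,n\). We argue by induction on \(n\), for all pairs \((G,\phi)\) at once. If \(n=0\), then \(C_0\) is the image of an idempotent matrix that vanishes over every \(\Lambda(G/N')\). By residual finiteness this matrix is zero.

Let \(n\geq1\). After adding contractible complexes, we may assume that \(C_0,\ldots,C_{n-1}\) are free. The complex \(\mathbb K\otimes C\) is acyclic. So, by partitioning bases from degree \(0\) upwards, we obtain decompositions \(C_i=X_i\oplus Y_i\), with \(X_0=0\) and \(Y_n=0\), such that each component
\[\Phi_i\colon X_i\to Y_{i-1}\]
of the differential \(d\) becomes an isomorphism over \(\mathbb K\). Choose \(Q\) such that \(C_n\oplus Q\) is free of finite rank, and a map \(\Psi\) from \(Q\) to a free module that becomes an isomorphism over \(\mathbb K\); a suitable coordinate projection will do. Then \(\Psi\oplus\Phi_1\oplus\cdots\oplus\Phi_n\) is given by a square matrix that is invertible over \(\mathbb K\).

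Apply Proposition~\ref{twosided} and Lemma~\ref{fredholm} to this matrix, obtaining \(N\), \(\psi\) and \(M=\ker\psi\). The conclusion of the lemma passes to each summand \(\Phi_i\). Hence \(Y_i=\Phi_{i+1}(X_{i+1})\oplus D_i\), where \(D_i\) is a topological summand of a finitely generated free \(\Lambda(M)\)-module and \(D_n=0\). It follows that
\[C_i=X_i\oplus d(X_{i+1})\oplus D_i\]
as topological \(\Lambda(M)\)-modules. The subcomplex \(E\) with \(E_i=X_i\oplus d(X_{i+1})\) has a continuous contraction, and
\begin{equation}\label{split} 0\to E\to C\to D\to0\end{equation}
is continuously split in each degree. Here \(D=C/E\) is a perfect complex over \(\Lambda(M)\), concentrated in degrees \(0,\ldots,n-1\).

\begin{claim} The perfect complex \(C^\sharp=\Lambda(N)\otimes_{\Lambda(M)}D\) satisfies \eqref{hyp} for the group \(N\).
\end{claim}
\begin{proof} Let \(N_1\unlhd N\) have finite index and put \(L=N_1'\). Since \(\psi\) takes values in \(\bbz\), we have \(L\leq M\). Apply the additive functor \(X\mapsto X/\overline{I_LX}\) to \eqref{split}. The sequence remains exact and its first term remains contractible. The other two terms become \(\Lambda(N/L)\otimes_{\Lambda(N)}C\) and \(\Lambda(M/L)\otimes_{\Lambda(M)}D\). The former is acyclic, and hence so is the latter. Extending scalars from \(\Lambda(M/L)\) to \(\Lambda(N/L)\) gives the claim.
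\end{proof}

By induction, \(C^\sharp\) is acyclic. Since \(\Lambda(M)\) is a direct summand of the right \(\Lambda(M)\)-module \(\Lambda(N)\), the complex \(D\) is acyclic. By \eqref{split}, so is \(C\).
\end{proof}

\section{Detecting Poincar\'e duality and isomorphisms}\label{sect:duality}

\begin{proof}[Proof of Theorem~\ref{acyclic}] Induction from a finite index subgroup takes finite modules to finite modules, so the hypothesis passes to such subgroups. In particular, we may assume that \(G\) is RFRS. Let \(N\unlhd G\) have finite index. Every maximal ideal of \(\bbz[A_N]\) has finite residue field, and the perfect complex \(\bbz[A_N]\otimes_{\bbz[N]}C\) is acyclic over each of these fields. By Nakayama's lemma it is acyclic. Hence \(k[G/N']\otimes_{\bbz[G]}C\) is acyclic for every field \(k\).

Let \(\phi\) be the projection of \(G\times\bbz\) onto \(\bbz\), so that \(\Lambda_\phi(G\times\bbz)=k[G](\!(t)\!)\). Every finite index normal subgroup \(U\) of \(G\times\bbz\) contains some \(N\) as above, and then \(N'\leq U'\). So \(k[G](\!(t)\!)\otimes_{\bbz[G]}C\) satisfies \eqref{hyp}. By Theorem~\ref{main} it is acyclic, and therefore so is its direct summand \(k\otimes_\bbz C\). Thus \(C\) is a complex of free abelian groups that is acyclic over \(\bbq\) and over every \(\bbf_p\). It follows that \(C\) is acyclic.
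\end{proof}

\begin{proof}[Proof of Theorem~\ref{duality}] If \(G\) is an orientable Poincar\'e duality group, then so is \(\widehat G\), by goodness. Conversely, suppose that \(\widehat G\) is one, of dimension \(n\). By goodness, \(\HH_{n+1}(G,\bbf_p)=0\) and \(\HH_n(G,\bbf_p)\simeq\bbf_p\) for every \(p\). The integral homology of \(G\) is finitely generated. So \(\HH_n(G,\bbz)\) is infinite cyclic, and a generator \(z\) maps to a generator of every \(\HH_n(G,\bbf_p)\).

Let \(P_*\) be a perfect resolution of \(\bbz\) over \(\bbz[G]\), and let \(P^*\) be its dual, made into a complex of left modules through \(g\mapsto g^{-1}\). The cap products
\[z\cap-\colon\HH^i(G,V)\to\HH_{n-i}(G,V)\]
are induced, for all modules \(V\), by a single chain map \(P^{n-*}\to P_*\). If \(V\) is a finite \(\bbf_p[G]\)-module, then \(\HH_{n-i}(G,V)\) is dual to \(\HH^{n-i}(G,V^*)\), and \(z\cap-\) is adjoint to the cup product pairing. So it is an isomorphism. By the five lemma, the same holds for every finite \(V\). Theorem~\ref{acyclic} now shows that the cone of \(P^{n-*}\to P_*\) is acyclic. Hence \(z\cap-\) is an isomorphism for every \(V\), as required.

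For the last assertion, pass to corresponding subgroups of index at most two to achieve orientability. Then recall that a torsion-free finite extension of a Poincar\'e duality group is a Poincar\'e duality group of the same dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{grothendieck}] Since \(H\) is residually finite, \(u\) is injective, and we regard it as an inclusion. Intersecting with an open subgroup of \(\widehat G\) replaces \(H\) and \(G\) by subgroups of the same finite index. So we may assume that both are of type \(\FP\), with perfect resolutions \(P^H_*\) and \(P^G_*\) of \(\bbz\). By goodness, the natural chain map
\[\bbz[G]\otimes_{\bbz[H]}P^H_*\to P^G_*\]
is a homology isomorphism with any finite coefficients. By Theorem~\ref{acyclic} its cone is acyclic. In degree zero, this says that \(\bbz[G/H]\to\bbz\) is an isomorphism.
\end{proof}

\begin{cor}\label{algorithm} There is an algorithm which, given a finite aspherical complex with virtually RFRS fundamental group \(G\), decides whether \(G\) is a Poincar\'e duality group.
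\end{cor}
\begin{proof} Acyclicity of a finite free complex over \(\bbz[G]\) is decidable. Indeed, \(G\) is finitely presented and residually finite, so we can solve its word problem. We search simultaneously for a contraction and for a finite module over which the complex is not acyclic. By Theorem~\ref{acyclic}, one of the two searches terminates.

Now run through \(G\) and its subgroups of index two, and through the degrees in which their integral homology is infinite cyclic. In each case, test the cone of the cap product with a generator.
\end{proof}

\section{Detecting fibred classes}\label{sect:fibring}

In this section \(k\) is algebraically closed. If \(N\) is of type \(\FP\), then \(Z(N)\) is the support of the finitely generated \(k[A_N]\)-module \(\HH_*(N,k[A_N])\). In view of Theorem~\ref{sikorav}, the following statement implies Theorem~\ref{tropical}.

\begin{teo}\label{onesided} Let \(G\) be a virtually RFRS group of type \(\FP\) and let \(\phi\colon G\to\bbz\) be non-zero. Then \(\HH_*(G,\Lambda_\phi(G))=0\) if and only if \(\phi|_N\notin\Trop Z(N)\) for every subgroup \(N\) of finite index.
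\end{teo}
\begin{proof} Let \(P_*\) be a perfect resolution of \(k\) over \(k[G]\) and put \(C=\Lambda_\phi(G)\otimes_{k[G]}P_*\). By Lemma~\ref{abelian}, \(\phi|_N\notin\Trop Z(N)\) if and only if
\[\Lambda_\phi(A_N)\otimes_{k[N]}P_*=\Lambda_\phi(A_N)\otimes_{\Lambda_\phi(N)}C\]
is acyclic. This holds for all \(N\) if \(C\) is acyclic. Conversely, if it holds for all \(N\), then the restriction of \(C\) to a RFRS subgroup of finite index satisfies \eqref{hyp}, and Theorem~\ref{main} applies.
\end{proof}

An isomorphism of profinite completions identifies the points and the formal germs of the characteristic varieties over \(\overline{\bbf}_p\) (compare \cite{Su26}). This identification need not be algebraic, and tropicalizations live at infinity. So we have to study a formal germ that is algebraic with respect to two different lattices.

Let \(k=\overline\bbf_p\). Let \(\mathbf A\) be a free \(\bbz_p\)-module of finite rank, and let \(A_1,A_2\leq\mathbf A\) be the subgroups generated by two of its bases. The power series ring \(k[\![\mathbf A]\!]\) is the completed local ring at the identity of both tori \(\Hom(A_i,k^\times)\). Let \(Y_i\subseteq\Hom(A_i,k^\times)\) be irreducible subvarieties that contain the identity as a smooth point. Assume that their completed local rings there are the same quotient \(\mathcal O\) of \(k[\![\mathbf A]\!]\).

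Write \([x]\) for the image of \(x\in\mathbf A\) in \(\mathcal O^\times\), and put
\[W_i=\{x\in A_i\colon[x]=1\}\,,\qquad\Gamma=[A_1]\cap[A_2]\,.\]
The function fields \(E_i=k(Y_i)\) are subfields of the field of fractions \(F\) of \(\mathcal O\).

\begin{lem}\label{twolattices} The groups \(W_1\) and \(W_2\) span the same \(\bbq_p\)-subspace of \(\mathbf A\otimes\bbq\). Moreover, \(\phi\in\Hom(A_i,\bbq)\) lies in \(\Trop Y_i\) if and only if \(\phi(W_i)=0\) and the resulting homomorphism \(\Gamma\to\bbq\) is induced by a real valuation of \(k(\Gamma)\) that is trivial on \(k\).
\end{lem}

The proof adapts Kolchin's argument for the independence of exponentials. As in the work of Abramovich and Voloch \cite{AV92}, it uses Hasse derivatives.

\begin{proof} Choose local parameters \(u_1,\ldots,u_d\in E_1\), so that \(\mathcal O=k[\![u_1,\ldots,u_d]\!]\). The corresponding Hasse derivatives \(\partial^{(\nu)}\) act on \(F\). They preserve \(E_1\), which is finite and separable over \(k(u_1,\ldots,u_d)\). If \(q\) is a power of \(p\), then \(E_1\cap F^q=E_1^q\), and \(\partial^{(\nu)}\) is \(F^q\)-linear for \(|\nu|<q\). An element killed by all \(\partial^{(\nu)}\) with \(\nu\neq0\) lies in \(k\).

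For \(x\in\mathbf A\), choose \(x_q\in A_1\) congruent to \(x\) modulo \(q\mathbf A\). Then
\begin{equation}\label{qth} [x]\in[x_q]\,F^q\,.\end{equation}

\begin{claim}\label{rational} If \([x]=1\), then \(x\in\bbq_pW_1\). If \([x]\in E_1\), then some positive power of \([x]\) lies in \([A_1]\).
\end{claim}
\begin{proof} Take divisors on a normal projective model of \(E_1\). The homomorphism \(\delta(a)=\dv[a]\) on \(A_1\) has kernel \(W_1\), because \([a]\) takes the value \(1\) at the identity. Extend \(\delta\) linearly to \(\mathbf A\). If \([x]\in E_1\), then \eqref{qth} gives \(\dv[x]\equiv\delta(x_q)\pmod q\) for every \(q\). So \(\delta(x)=\dv[x]\), which has integer coefficients. By linear algebra, \(x\in\bbq A_1+\bbq_pW_1\), and \(x\in\bbq_pW_1\) if \([x]=1\). Since \([\,\cdot\,]\) is trivial on \(\bbz_pW_1\), the claim follows.
\end{proof}

By symmetry, we obtain the first assertion of the lemma.

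\begin{claim}\label{independent} Elements of \([\mathbf A]\) that are distinct modulo \(E_1^\times\) are linearly independent over \(E_1\).
\end{claim}
\begin{proof} Otherwise, take a shortest relation and normalize it as \(1+\sum_ja_j[x_j]=0\), with \(a_j\in E_1^\times\) and \([x_j]\notin E_1\). By \eqref{qth}, each \(\partial^{(\nu)}\) preserves the line \(E_1[x_j]\). For \(\nu\neq0\) it produces a shorter relation, so it kills every \(a_j[x_j]\). Then \(a_j[x_j]\in k\), a contradiction.
\end{proof}

We prove the second assertion for \(i=2\). The conditions are clearly necessary, so suppose that \(\phi\) satisfies them. Choose \(x_1,\ldots,x_r\in A_2\) whose images form a basis of \(([A_2]/\Gamma)\otimes\bbq\). By Claim~\ref{rational}, no non-trivial Laurent monomial in the \([x_j]\) lies in \(E_1\). By Claim~\ref{independent}, the \([x_j]\) are algebraically independent over \(E_1\), and so over \(k(\Gamma)\). Hence the given valuation of \(k(\Gamma)\) extends to \(k(\Gamma,[x_1],\ldots,[x_r])\) with value \(\phi(x_j)\) on \([x_j]\). It extends further to the finite extension \(E_2\). The result agrees with \(\phi\) on a finite index subgroup of \(A_2\), and therefore on \(A_2\).
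\end{proof}

We now prove Theorem~\ref{fibring}. The map \(B\) is obtained by specializing matrix coefficients, a device due to Liu \cite{Li23}.

\begin{proof}[Proof of Theorem~\ref{fibring}] Identify both completions with a profinite group \(P\). Each \(\phi\in\HH^1(G_i,\bbq)\) extends to a continuous homomorphism \(\widehat\phi\colon P\to\bbq_p\). This gives an isomorphism \(\HH^1(G_1,\bbq)\otimes\bbq_p\simeq\HH^1(G_2,\bbq)\otimes\bbq_p\). Let \((\alpha_{ij})\) be its matrix in rational bases.

There is a \(\bbq\)-linear map \(\epsilon\colon\bbq_p\to\bbq\) with \(\epsilon(1)=1\) and \(\det(\epsilon(\alpha_{ij}))\neq0\). Indeed, consider the affine space of functionals on the \(\bbq\)-span of \(1\) and the \(\alpha_{ij}\) that send \(1\) to \(1\). The determinant is a polynomial on this space. It is non-zero at the \(\bbq_p\)-point given by the inclusion, and so at some rational point. Therefore
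\[B\phi=\epsilon\circ\widehat\phi|_{G_2}\]
defines an isomorphism \(\HH^1(G_1,\bbq)\to\HH^1(G_2,\bbq)\).

Fix an open subgroup \(U_0\leq P\) such that both groups \(G_i\cap U_0\) are of type \(\FP\). Let \(U\leq U_0\) be open, and put \(N_i=G_i\cap U\) and \(A_i=A_{N_i}\). By Theorems~\ref{sikorav} and~\ref{onesided}, it suffices to show that
\begin{equation}\label{match} \phi|_{N_1}\in\Trop Z(N_1)\iff(B\phi)|_{N_2}\in\Trop Z(N_2)\,.\end{equation}

The groups \(A_1\) and \(A_2\) have the same profinite completion, namely the maximal torsion-free abelian quotient of \(U\). Let \(\mathbf A\) be its pro-\(p\) part. As \(k^\times\) is a torsion group, \(A_1\) and \(A_2\) have the same characters \(\chi\) with values in \(k^\times\). The map \(a\mapsto\chi(a)a\) identifies the completion of \(k[A_i]\) at \(\chi\) with \(k[\![\mathbf A]\!]\). The completion of \(\HH_*(N_i,k[A_i])\) at \(\chi\) is the inverse limit of the homology of \(N_i\) with coefficients in the quotients of this ring by powers of its maximal ideal. These coefficient modules are defined over a finite field, so by goodness the limit does not depend on \(i\). Hence \(Z(N_1)\) and \(Z(N_2)\) have the same points and the same formal germs.

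Let \(Y_1\) be a component of \(Z(N_1)\), and choose \(\chi\in Y_1\) at which \(Z(N_1)\) is smooth. Then \(\chi\) is a smooth point of \(Z(N_2)\) and lies on a unique component \(Y_2\). By symmetry, every component of \(Z(N_2)\) occurs in such a pair. After translation by \(\chi^{-1}\), which does not change tropicalizations, Lemma~\ref{twolattices} applies to \(Y_1\) and \(Y_2\).

Let \(V_i\leq\HH^1(G_i,\bbq)\) consist of the classes whose restriction to \(N_i\) vanishes on \(W_i\). Since \(W_1\) and \(W_2\) have the same \(\bbq_p\)-span, we have \(\dim V_1=\dim V_2\) and \(B(V_1)\subseteq V_2\). So \(B^{-1}(V_2)=V_1\). Now let \(\phi\in V_1\), and let \([a_1]=[a_2]\in\Gamma\) with \(a_i\in A_i\). By Claim~\ref{rational}, \(a_1-a_2\in\bbq_pW_1\). Thus \(\widehat\phi(a_2)=\phi(a_1)\in\bbq\), and so \((B\phi)(a_2)=\phi(a_1)\). Hence \(\phi\) and \(B\phi\) induce the same homomorphism on \(\Gamma\). By Lemma~\ref{twolattices}, \(\phi|_{N_1}\in\Trop Y_1\) if and only if \((B\phi)|_{N_2}\in\Trop Y_2\). This proves \eqref{match}.
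\end{proof}

\section{Cohomological dimension is not detected}\label{sect:dimension}

We use the reflection group trick of Davis to place a prescribed module in the top cohomology of a hyperbolic group.

Let \(Q\) be a finitely presented group. The Rips construction \cite{Ri82} gives a torsion-free \(C'(1/6)\) group \(\Pi\) and a finitely generated normal subgroup \(K\) with \(\Pi/K\simeq Q\). The presentation complex \(X\) of \(\Pi\) is aspherical, and \(\Pi\) is hyperbolic and virtually compact special (\cite{Wis04,Ag13}). The right \(\bbz[\Pi]\)-module
\[E=I_Q=I_\Pi/I_K\bbz[\Pi]\]
is finitely presented. Write it as the cokernel of a \(b\times a\) matrix \((\lambda_{ij})\) acting on columns.

Attach circles \(x_1,\ldots,x_a\) to the vertex of the graph \(X^{(1)}\). Then attach \(b\) discs along products of conjugates \(wx_j^{\pm1}w^{-1}\), using in the \(i\)-th product one factor for each term \(\pm w\) of each \(\lambda_{ij}\). Call the resulting complex \(L\). Collapsing the \(x_j\) extends to a map \(L\to X^{(1)}\subseteq X\). Let \(Y\) be the mapping cylinder of \(L\to X\). For any \(\Pi\)-module \(V\), Fox calculus gives \(\HH^2(L,V)\simeq E\otimes_{\bbz[\Pi]}V\). The map \(\HH^2(X,V)\to\HH^2(L,V)\) is zero, because it factors through the cohomology of a graph. Hence
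\begin{equation}\label{chamber} \HH^3(Y,L;V)\simeq E\otimes_{\bbz[\Pi]}V\,.\end{equation}

By a result of Dranishnikov (see \cite{PS09}), the \(2\)-complex \(L\) has a flag triangulation with no empty squares. As mirrors on \(Y\), take the stars of the vertices of \(L\) in its barycentric subdivision. Put \(R=(\bbz/2)^{L^{(0)}}\), and let \(\mathcal U=(R\times Y)/{\sim}\) be obtained by gluing copies of \(Y\) along these mirrors. By \cite[Sec. 11.1]{Da08}, \(\mathcal U\) is a finite aspherical \(3\)-complex. Its fundamental group \(G_Q\) has finite index in \(W\rtimes\Pi\), where \(W\) is the right-angled Coxeter group whose nerve is the \(\Pi\)-cover \(\widetilde L\) of \(L\).

\begin{lem}\label{special} The group \(G_Q\) is hyperbolic and virtually compact special.
\end{lem}
\begin{proof} The group \(W\rtimes\Pi\) acts cocompactly on the Davis cube complex \(\Sigma\) of \(W\). The vertex stabilizers are the conjugates of \(\Pi\), and the stabilizers of the other cubes are finite. The complex \(\widetilde L\) is flag with no empty squares, so \(\Sigma\) is CAT(0) and hyperbolic. Each edge of \(\Sigma\) lies in finitely many squares, and an embedded circuit of given length bounds a disc made of boundedly many squares. So the \(1\)-skeleton of \(\Sigma\) is a fine graph, and \(W\rtimes\Pi\) is hyperbolic relative to \(\Pi\) (\cite{Bo12}). As \(\Pi\) is hyperbolic, so is \(W\rtimes\Pi\), and \(\Pi\) is quasiconvex in it.

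By \cite[Thm. D]{GM23}, a hyperbolic group acting cocompactly on a CAT(0) cube complex with quasiconvex, virtually compact special cell stabilizers is virtually compact special.
\end{proof}

\begin{lem}\label{topdegree} We have \(\cd(G_Q)=3\) if and only if \(Q\neq1\). If \(Q\) has no non-trivial finite quotient, then \(\HH^3(G_Q,V)=0\) for every finite module \(V\).
\end{lem}
\begin{proof} The copies of \(L\) form a \(2\)-dimensional subcomplex of \(\mathcal U\). So, for any \(G_Q\)-module \(V\), the group \(\HH^3(G_Q,V)\) is a quotient of a direct sum of groups \(\HH^3(Y,L;V_r)\). Here \(V_r\) is the restriction of \(V\) to the copy of \(Y\) indexed by \(r\in R\). If \(Q=1\), these groups vanish by \eqref{chamber}, and \(\cd(G_Q)\leq2\).

If \(Q\) has no non-trivial finite quotient, then \(K\) is dense in \(\widehat\Pi\). A derivation from \(\Pi\) to a finite module that vanishes on \(K\) is then zero. So \(E\) has no non-zero finite quotient, and by duality \(E\otimes_{\bbz[\Pi]}V_r=0\) whenever \(V\) is finite. This proves the second assertion.

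Finally, let \(Q\neq1\) and pull back \(V=\bbz[\Pi]\) along the folding map \(\mathcal U\to Y\). Given a cochain \(c\) on \(\mathcal U\), the alternating sum \(\sum_{r\in R}\operatorname{sgn}(r)\,r^*c|_Y\) vanishes on \(L\), since each cell of the subdivision of \(L\) lies in a mirror. This sum is a left inverse to extension by zero. Hence \(\HH^3(Y,L;V)\simeq E\neq0\) embeds in \(\HH^3(G_Q,V)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dimension}] Take for \(Q\) Higman's infinite group with no non-trivial finite quotient. By Lemma~\ref{special}, \(G_Q\) is good, so Lemma~\ref{topdegree} gives the first assertion. For general \(Q\), a presentation of \(G_Q\) can be computed from one of \(Q\). The second assertion follows, since triviality of finitely presented groups is undecidable.
\end{proof}

By \cite{BM91}, \(\check{\HH}^2(\partial G_Q,\bbz)\simeq\HH^3(G_Q,\bbz[G_Q])\). This group vanishes exactly when \(\cd(G_Q)\leq2\), which gives the statement about boundaries made in the introduction.

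\section{Further directions}\label{sect:further}

Theorem~\ref{fibring} concerns one characteristic at a time. Our proof does not give an integral version, because Theorem~\ref{kielak} needs a field and because tropicalizations in mixed characteristic would also have to be compared.

\begin{Conj} Admitting an epimorphism onto \(\bbz\) whose kernel is of type \(\FP_\infty\) over \(\bbz\) is a profinite invariant of the groups in \(\cS\).
\end{Conj}

In Corollary~\ref{grothendieck}, the goodness of \(H\) is used only to compare homology with finite coefficients. We do not know whether a virtually compact special group can have a proper subgroup of type \(\FP\) whose inclusion induces an isomorphism of profinite completions. By the corollary, such a subgroup could not be good.

\end{document}
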